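\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\DeclareMathOperator{\Out}{\mathsf{Out}}
\DeclareMathOperator{\Aut}{\mathsf{Aut}}
\DeclareMathOperator{\IA}{IA}
\DeclareMathOperator{\Ax}{Ax}
\DeclareMathOperator{\Cyl}{Cyl}
\DeclareMathOperator{\vol}{vol}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\B}{\mathcal B}
\newcommand{\K}{\mathcal K}
\newcommand{\Y}{\mathcal Y}
\newcommand{\FS}{\mathcal{FS}}
\newcommand{\bdy}{\partial}
\newcommand{\eps}{\varepsilon}

\title{The free splitting complex and the\\ uniform power alternative for $\Out(F_n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

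A group satisfies the \emph{power alternative} if any two of its elements have nonzero powers which either commute or generate a free group of rank two. It satisfies the \emph{uniform power alternative} if one exponent serves for all pairs. The Tits alternative only asserts that a large subgroup contains a free subgroup somewhere. The uniform power alternative specifies a free basis, by a formula that does not depend on the subgroup.

Here are some examples. Right-angled Artin groups satisfy the alternative with exponent one \cite{Bau}. The group $GL_3(\Z)$ does not satisfy it at all, because it contains the Heisenberg group. Mapping class groups satisfy the power alternative by work of Ivanov and McCarthy \cite{Iva,McC}. Using the curve complex, Fujiwara found a uniform exponent for pairs of pseudo-Anosov classes \cite{Fuj}, and Mangahas found uniformly short free bases in all subgroups that are not virtually abelian \cite{Man}.

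For $\Out(F_n)$ the Tits alternative is due to Bestvina, Feighn and Handel \cite{BFH}. High powers generate free groups for suitably independent exponentially growing elements \cite{BFH0,BFH,Gho}, and for filling pairs of Dehn twists by Clay and Pettet \cite{CP}, who raised the problem of extending Mangahas' theorem. Bering obtained a uniform exponent for pairs of linearly growing elements \cite{Ber}. Hagen, Martin and Sartori treated free-by-cyclic groups \cite{HMS}.

\smallskip\noindent\textbf{Overview of results.}
We prove the uniform power alternative for $\Out(F_n)$, with no hypothesis on the pair. Our starting point is the work of Handel and Mosher \cite{HM2} on the free splitting complex $\FS(F_n)$. They showed that an element is loxodromic exactly when it has a filling lamination, and that two loxodromics are co-axial or independent. They also showed that the action is not acylindrical, so the usual route to uniform exponents is closed. We show that the failure of acylindricity along an axis is entirely accounted for by the stabilizer of that axis, with a constant depending only on the rank. Two further arguments deal with the pairs that laminations cannot tell apart.

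\smallskip\noindent\textbf{Statements of results.}

\begin{theorem}\label{main}
For each $n$ there is $N\ge1$ such that, for all $\phi,\psi\in\Out(F_n)$, the elements $\phi^N$ and $\psi^N$ either commute or generate a free group of rank two.
\end{theorem}

The same holds in $\Aut(F_n)$, which embeds in $\Out(F_{n+1})$. The theorem also gives a quantitative form of the Tits alternative.

\begin{cor}
There is $R=R(n)$ such that, if a finite set $S\subset \Out(F_n)$ generates a subgroup that is not virtually abelian, then two words of length at most $R$ in $S^{\pm1}$ generate a free group of rank two.
\end{cor}

\begin{proof}
The kernel of the action of $\langle S\rangle$ on $H_1(F_n;\Z/3)$ has bounded index, so it is generated by words of bounded length. Two of these do not commute. By Fact~\ref{level}(2), neither do their $N$th powers.
\end{proof}

Theorem~\ref{main} is assembled from three results. The first is a uniform version of the dichotomy in \cite[Theorem 1.2]{HM2}. In particular every loxodromic has the WWPD property, which was proved for certain loxodromics in \cite{HMb}. We write $\tau$ for stable translation length and $\Ax$ for the axis.

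\begin{theorem}\label{overlap}
There is $L=L(n)$ with the following property. Let $\phi$ act loxodromically on $\FS(F_n)$, with filling laminations $\Lambda^\pm$, and let $h\in\Out(F_n)$. If the projection of $h\Ax(\phi)$ to $\Ax(\phi)$ has diameter greater than $L\tau(\phi)$, then $h$ preserves $\{\Lambda^+,\Lambda^-\}$.
\end{theorem}

The second concerns elements that grow polynomially relative to a free factor system, which may be empty.

\begin{theorem}\label{poly}
There is $N=N(n)$ with the following property. Let $\phi,\psi\in \Out(F_n)$ act trivially on $H_1(F_n;\Z/6)$ and preserve a proper free factor system $\F$ that carries all their attracting laminations. If they fix no common free splitting, then $\phi^N,\psi^N$ generate a free group of rank two.
\end{theorem}

The third covers the free-by-abelian groups that occur in stabilizers of splittings.

\begin{theorem}\label{aut}
There is $N=N(n)$ such that, if $\Phi,\Psi\in\Aut(F_n)$ have commuting images in $\Out(F_n)$, then $\Phi^N,\Psi^N$ either commute or generate a free group of rank two.
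\end{theorem}

\smallskip\noindent\textbf{The case of rank $2$.}
Theorem~\ref{main} is clear for $n\le2$, since $\Out(F_2)$ is virtually free.

\smallskip\noindent\textbf{Remarks on the proofs.}
We rely on Handel and Mosher's quantitative theory of relative free splitting complexes \cite{RI,RII,RIII} and on the subfactor projections of Bestvina and Feighn \cite{BF}. Our well function is a one-sided variant of the one in \cite{HM2}, and the chains of free factors that control it follow the treatment of filling paths in \cite{RIII}. Our waves are the innermost discs of Hatcher's sphere surgery \cite{Hat}. Playing ping-pong with them was suggested by Leininger's proof of the Behrstock inequality; see \cite{Man}, and \cite{SS} for spheres. Lemma~\ref{few} is in the spirit of Whitehead's cut vertex lemma and of Webb's finiteness arguments \cite{Webb}. The quadrants of Section~\ref{SPoly} are Guirardel's light quadrants \cite{Gui}. The volume count in Lemma~\ref{gap} descends from the count of Nielsen paths in \cite{BH}.

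\setcounter{tocdepth}{2}
\tableofcontents

\section{Background}

\paragraph{Conventions.}
We write $F=F_n$, and all actions are on the left. \emph{Bounded} means bounded in terms of $n$ and of any constants named in the statement being proved. A pair is \emph{free} if it generates a free group of rank two. Being free and commuting both pass to powers, so we may always replace elements by bounded powers.

A \emph{splitting} is a nontrivial minimal action of $F$ on a simplicial tree with trivial edge stabilizers. It is \emph{relative to} a free factor system $\F$ if the groups in $\F$ are elliptic. A collection of subgroups or lines \emph{fills} if no proper free factor system carries it. See \cite[Section 2]{HM2} for laminations and free factor supports. A \emph{lift} of an outer automorphism is a representative in $\Aut(F)$.

\paragraph{The level three subgroup.}
Let $\IA(3)$ be the kernel of the action of $\Out(F)$ on $H_1(F;\Z/3)$.

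\begin{fact}\label{level}
Let $\theta\in\IA(3)$.
\begin{enumerate}
\item Every $\theta$-periodic conjugacy class, free factor or splitting is fixed, and $\theta$ acts trivially on the quotient graph of a fixed splitting \cite{HM3}, \cite[Lemma 2.6]{HW}.
\item Roots are unique in $\IA(3)$ \cite{Gue}.
\item A subgroup of $\IA(3)$ containing no free pair is abelian \cite{BFH,HM4}.
\item If a proper $\theta$-invariant free factor system $\B$ carries all attracting laminations of $\theta$, then $\theta$ fixes a splitting relative to $\B$ \cite[proof of Lemma 4.3]{HM2}.
\item If $\theta$ fixes a splitting and a nonzero power of a lift $\Theta$ fixes an oriented edge, then $\Theta$ fixes that oriented edge.
\end{enumerate}
\end{fact}

Items (2) and (3) also hold in the preimage of $\IA(3)$ in $\Aut(F)$, by embedding it in rank $n+1$. Item (5) follows by comparing $\Theta$ with the unique lift that fixes the edge.

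\paragraph{Chain conditions.}
A strictly increasing chain of proper free factor systems has at most $2n$ terms. The subgroup of $\Out(F)$ fixing each member of a set of conjugacy classes is called a \emph{McCool group}. Strict chains of McCool groups have bounded length \cite[1.5]{GL1}.

\paragraph{Free splitting complexes.}
We take $\FS(F;\B)$ to be the graph whose vertices are the splittings relative to $\B$, two being adjacent if they are \emph{compatible}, that is, have a common refinement. Put $\FS(F)=\FS(F;\emptyset)$. The \emph{axis} of a loxodromic is a uniform quasigeodesic joining its fixed points; it is well defined up to bounded distance.

\begin{fact}\label{complex}\quad
\begin{enumerate}
\item The graphs $\FS(F;\B)$ are uniformly hyperbolic, and fold paths are uniform reparameterized quasigeodesics in them \cite{HM1,RI}. Hence geodesics of $\FS(F;\B)$ are uniform reparameterized quasigeodesics in $\FS(F)$.
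\item There is $c=c(n)>0$ such that every element preserving $\B$ is either elliptic on $\FS(F;\B)$ or has $\tau\ge c$ there \cite[Theorems A, B]{RIII}.
\item An element is loxodromic on $\FS(F)$ if and only if it has a filling lamination pair $\Lambda^\pm$. Filling laminations correspond bijectively and equivariantly to endpoints of axes, and $\Lambda^+$, $\Lambda^-$ have the same stabilizer \cite[1.1--1.3]{HM2}.
\end{enumerate}
\end{fact}

\paragraph{Projection systems.}
Let $\Y$ index a family of $\delta$-hyperbolic spaces $X_p$, and for $p\ne q$ let $\pi_p(q)\subset X_p$ be a nonempty set of diameter at most $K$. Write $d_p(q,r)$ for the diameter of $\pi_p(q)\cup\pi_p(r)$. The \emph{projection axioms} are:
\begin{itemize}
\item for distinct $p,q,r$, at most one of $d_p(q,r)$, $d_q(p,r)$, $d_r(p,q)$ exceeds $K$;
\item for given $q,r$, only finitely many $p$ have $d_p(q,r)>K$.
\end{itemize}

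\begin{fact}\label{proj}\quad
\begin{enumerate}
\item Under these axioms the $X_p$ embed isometrically and equivariantly in a hyperbolic space in which distinct $X_p$ have bounded projections to each other. The constants depend only on $\delta$ and $K$ \cite{BBF}.
\item For $n\ge3$, the conjugacy classes $[A]$ of proper free factors of rank at least two have an equivariant finite coloring such that, for each color, the spaces $\FS(A)$ carry equivariant projections satisfying the axioms \cite[Main Theorem]{BF}.
\end{enumerate}
\end{fact}

\paragraph{Uniform ping-pong.}
The next lemma is modeled on \cite{Fuj}.

\begin{lemma}\label{pingpong}
Let $\Gamma=\langle g,h\rangle$ act on a $\delta$-hyperbolic geodesic space, with $\tau(g)\ge c>0$. Assume:
\begin{itemize}
\item[(W)] if $\gamma\in\Gamma$ and the projection of $\gamma\Ax(g)$ to $\Ax(g)$ has diameter greater than $L\tau(g)$, then $\gamma$ fixes both endpoints of $\Ax(g)$.
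\end{itemize}
If no nonzero power of $h$ fixes both endpoints, then $g^N,h^N$ is a free pair for some $N=N(\delta,c,L)$.
\end{lemma}

\begin{proof}
We begin with an observation. Suppose $\tau(a)$ is much larger than $\delta$, that $\tau(b)\le R\tau(a)$, and that each $b^j\Ax(a)$ with $j\ne0$ has projection to $\Ax(a)$ of diameter at most $R\tau(a)$. The set $Z$ of points moved at most $\tau(b)+100\delta$ by $b$ is nonempty, $b$-invariant and uniformly quasiconvex. Its projection to $\Ax(a)$ has diameter at most $2R\tau(a)+O(\delta)$, since otherwise $b\Ax(a)$ would have too large a projection. The smallest neighborhood of $Z$ that meets $\Ax(a)$ has the same projection up to $O(\delta)$, and it meets every $b^j\Ax(a)$. So all these lines project into a single segment of length $O(R)\tau(a)$. Ping-pong with the set of points that project far from this segment shows that $a^m,b$ is free for $m\ge m(R)$.

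Pass to a power so that $\tau=\tau(g)$ is much larger than $\delta$, and assume $L\ge 2$. If $\tau(h)\le2L\tau$, take $a=g$ and $b=h$.

Otherwise take $a=h$ and $b=g^{\lceil 2L\rceil}$. The projection $I$ of $\Ax(h)$ to $\Ax(g)$ has length at most $2\tau(h)$. Suppose that $|j|\ge2L$ and that $g^j\Ax(h)$ fellow travels $\Ax(h)$ for length $10\tau(h)$. The two lines then leave $\Ax(g)$ together, at a common end of $I$ and $g^jI$. These are opposite ends, so $|I|=|j|\tau+O(\delta)$ and the two lines run in opposite directions. One period of $h$ beyond this point, $h^{\pm1}\Ax(g)$ and $g^jh^{\mp1}\Ax(g)$ fellow travel in opposite directions for length $\min(|I|,\tau(h))-O(\delta)>L\tau$. This contradicts (W). So the observation applies.
\end{proof}

\section{Half-spaces and waves}

\paragraph{Half-spaces.}
An oriented edge of a splitting $T$ points into a half-tree, which determines a clopen subset of $\bdy F$. We call both a \emph{half-space}. Two clopen sets \emph{cross} if the four intersections formed from them and their complements are nonempty, and they are \emph{nested} otherwise. Splittings correspond to $F$-invariant nested families of proper nonempty clopen sets with finitely many orbits.

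A set $U$ \emph{divides} a set $Z$ if $Z$ meets both $U$ and $U^c$. A clopen set is \emph{relative to $\F$} if it divides the boundary of no group in $\F$. A \emph{direction} $d$ at a vertex $v$ is an oriented edge leaving $v$, and $H(d)$ denotes its half-space. If $A$ is the stabilizer of $v$, then $\bdy F$ is the disjoint union of $\bdy A$ and the sets $H(d)$. A clopen set \emph{sits at $v$} if it divides none of these $H(d)$.

Let $U$ be a proper nonempty clopen set that is not a half-space of $T$. Orient each edge not crossing $U$ away from its undivided side. These edges point toward a finite subtree, the \emph{slice} of $U$ in $T$, whose edges are those crossing $U$. A half-space is divided by $U$ exactly when it contains a vertex of the slice. Let $i(U,T)$ be the number of edges crossing $U$. For a splitting $S$, let $i(S,T)$ be the sum of these numbers over representatives of the edge orbits of $S$.

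\paragraph{Cylinders.}
A \emph{cylinder} is a pair $(R,R')$ of disjoint nonempty clopen sets. We regard it as the set of lines from $R$ to $R'$. An edge path $\gamma$ defines the cylinder $\Cyl(\gamma)$ of lines containing it. An edge \emph{cuts} $(R,R')$ if it has $R$ on one side and $R'$ on the other. A splitting cuts a cylinder, or a path, if one of its edges does. The cutting edges form a segment. If there are none, then the convex hulls of $R$ and $R'$ share a vertex $v$, and every half-space containing $v$ meets both $R$ and $R'$. We say that $v$ \emph{sees} the cylinder.

A \emph{morphism} is an equivariant map of metric trees that is isometric on the edges of some subdivision. We write $\vol(S)$ for the length of $S/F$. The bounded cancellation lemma says that a morphism sends each geodesic of $S$ into the $\vol(S)$-neighborhood of the geodesic joining the images of its ends. See \cite[Lemma 3.1]{BFH0}; for a morphism of splittings it follows by factoring into folds.

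\begin{lemma}\label{bcc}
Let $\pi:S\to S'$ be a morphism of splittings.
\begin{enumerate}
\item Suppose $\pi$ is injective on a path $\gamma$, and $\gamma_0\subset\gamma$ is farther than $\vol(S)$ from the ends of $\gamma$. Then $\Cyl(\gamma)\subset\Cyl(\pi\gamma_0)$ and $\Cyl(\pi\gamma)\subset\Cyl(\gamma_0)$.
\item If $S$ does not cut a cylinder, the segment of $S'$ cutting it has length at most $2\vol(S)$.
\end{enumerate}
\end{lemma}

\begin{proof}
If either inclusion in (1) failed, some geodesic would have an image that backtracks more than $\vol(S)$. For (2), let $v$ see the cylinder and let $\eps$ be a cutting edge of $S'$. Neither side of $\eps$ lies in a single $H(d)$ at $v$. So each side contains both ends of a line through $v$, and therefore comes within $\vol(S)$ of $\pi(v)$.
\end{proof}

\paragraph{Waves.}
Let $e$ be a direction at a vertex $v$ of $T$, and put $H=H(e)^c$. A \emph{wave at $v$ with base $e$} is a clopen set $P$ sitting at $v$, with $\emptyset\ne P\subsetneq H$, such that all translates of $P$ and $H-P$ are nested. Thus $T$ has a refinement with a trivalent vertex whose directions are $H(e)$, $P$ and $H-P$. It is a wave \emph{of $U$} if $P=U\cap H$, and a wave of a splitting if it is a wave of one of its half-spaces. When $\theta\in\IA(3)$ fixes $T$, the wave is \emph{fixed} if the lift of $\theta$ fixing $e$ preserves $P$. Periodic waves are fixed, by Fact~\ref{level}(1) applied to the refinement.

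\begin{lemma}\label{wave}
Let $U$ be a half-space of a splitting $Y$.
\begin{enumerate}
\item If $U$ crosses a half-space $H_0$ of $T$, then $U\cap H$ is a wave for some half-space $H\subset H_0$ crossing $U$. If $U$ crosses no edge of $T$ and is not a half-space of $T$, it also has a wave.
\item If $P=U\cap H$ is a wave and $U$ crosses $H$, then $i(P,Y)+i(H-P,Y)<i(H,Y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Take $H=H(e)^c\subset H_0$ minimal among the half-spaces divided by $U$. Then $P=U\cap H$ sits at a vertex $v$, and we need only check nesting with $gP$ and $g(H-P)$ for $g\ne1$ fixing $v$. Renaming sides, assume $U\cap gU=\emptyset$. The set $H(e)$ meets $U$ and is not divided by $gU$, so it misses $gU$. Likewise $H(ge)$ misses $U$. Hence $P\cup H(e)\subset g(H-P)$, which gives the nesting. For the second assertion, take an edge of $T$ adjacent to the edge of $U$ in the refinement obtained by adding the orbit of $U$.

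(2) Every edge of $Y$ has a side $K$ contained in $U$ or in $U^c$, say in $U$. That edge does not cross $H-P$. If it crosses $P$, then $H$ divides both $K$ and $K^c\supset U^c$, so it crosses $H$. The edge of $U$ crosses $H$ but neither $P$ nor $H-P$.
\end{proof}

Replacing the orbit of $H$ by the orbits of $P$ and $H-P$ is called \emph{surgery}. Surgery on a fixed splitting along a fixed wave gives a fixed splitting.

The \emph{return group} of an edge path $\gamma$ is generated by the elements $g$ such that $g\gamma$ and $\gamma$ share an edge. The next lemma turns information about boundedly many powers into exact invariance.

\begin{lemma}\label{few}
Let $\theta\in\IA(3)$ preserve $\F$ and fix a splitting $T$. Let $\mathcal P$ be a finite set of edge paths in $T$ whose return groups, together with $\F$, fill. Let $Y$ be a splitting relative to $\F$ such that no $\theta^kY$ with $0\le k\le4^n$ cuts a path in $\mathcal P$. Then some edge of $Y$ crosses an edge of $T$, and every wave of $Y$ in $T$ is fixed.
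\end{lemma}

\begin{proof}
Call a pair of directions a \emph{turn} if a translate of a path in $\mathcal P$ passes through it. We first show:
\begin{itemize}
\item[$(*)$] Every proper nonempty clopen set $Z$ that is relative to $\F$ and sits at a vertex separates the two directions of some turn.
\end{itemize}
Suppose not, and let $B$ be the return group of $\gamma\in\mathcal P$. Any two edges of the subtree $B\gamma$ are linked by a chain of turns. So at each vertex the directions of $B\gamma$ are linked by turns at that vertex, and no translate of $Z$ divides $\bdy B$. By Whitehead's criterion in its boundary form \cite[Section 4]{CM}, a finite family of finitely generated subgroups does not fill if their boundaries are divided by no translate of some proper nonempty clopen set. This proves $(*)$. Applied to half-spaces of $Y$, it also gives the first assertion.

Let $P$ be a wave of $Y$ at $v$ with base $e$, and let $\Theta$ be the lift fixing $e$. Let $P_1,\dots,P_r$ be the atoms of the Boolean algebra of subsets of $H(e)^c$ generated by the $\Theta^kP$, $0\le k\le4^n$. No atom separates a turn that avoids $e$.

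Take $g\ne1$ fixing $v$, with $H(ge)\subset P_i$ and $H(e)\subset gP_j$. For $a\ne i$ and $b\ne j$, a turn can leave $P_a$ only through $e$, which is not in $gP_b$, and can leave $gP_b$ only through $ge$, which is not in $P_a$. So $P_a\cap gP_b$ separates no turn, and is empty by $(*)$. Thus $P_i^c\subset gP_j$, and all translates of the atoms are nested. They define a refinement of $T$ having a vertex of valence $r+1$ with trivial stabilizer, so $r<2n$. The algebra therefore has fewer than $4^n$ elements, and $P$ is periodic.
\end{proof}

\section{Theorem~\ref{overlap}: Overlapping axes in $\FS(F_n)$}

A long overlap produces many elements that almost fix a long segment of the axis. In Section~\ref{SEll} we show that an elliptic element of this kind preserves the lamination. In Section~\ref{SFlux} we show that an elliptic one exists.

\subsection{Markers and wells}\label{SWells}

Let $\phi$ be loxodromic on $\FS(F)$. By \cite{BH,RIII} it has a train track representative $f:G\to G$ on a splitting with no vertices of valence two. The transition matrix is primitive, and the \emph{tiles} $f^j(E)$ exhaust the generic leaves of $\Lambda^+$. A \emph{leaf segment} is a subpath of a tile. Suspending $f$ gives a $\phi$-invariant fold line through $G$, so $G$ is a bounded distance from $\Ax(\phi)$.

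There are fewer than $3n$ orbits of edges. After passing to a bounded power, we may assume that each $f(E)$ crosses every edge orbit more than $20n$ times, and crosses its own orbit at least four times with the orientation of $E$. Give $G$ the metric that $f$ expands by $\lambda>20n$, with edge lengths in $[1,\lambda]$. Let $G_m$ be $\phi^mG$ with its metric multiplied by $\lambda^m$. Then $f$ defines morphisms $G_{m+1}\to G_m$, and $\vol(G_m)<\lambda^{m+2}$.

Choose an edge $E$, and choose $f$ to represent a lift $\Phi$ such that the interior of $f(E)$ contains $E$ and a second translate of $E$ with the same orientation. Define the \emph{markers}
$$\sigma_m=\Phi^m\Cyl(f^3E).$$
By Lemma~\ref{bcc}(1) there is $g\ne1$ such that, with $g_m=\Phi^m(g)$,
$$\sigma_{m+1}\subset\sigma_m\cap g_m\sigma_m .$$
For $k\le m$ the axis of $g_m$ in $G_k$ has period at least $\lambda^m$, and its subpaths of length $\lambda^m$ are leaf segments. So the set of weak limits of the classes $[g_m]$, as $m\to\infty$, is $\Lambda^+$.

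The \emph{well} of a splitting $Y$ is
$$w(Y)=\inf\{m: Y\text{ cuts }\sigma_m\}.$$
Clearly $w(\phi Y)=w(Y)+1$. It is finite by the first two items below.

\begin{lemma}\label{well}\quad
\begin{enumerate}
\item If $Y$ cuts $\sigma_m$, then the segment of $Y$ cutting $\sigma_{m+n}$ has a filling return group, and every splitting compatible with $Y$ cuts $\sigma_{m+n}$. Thus $w$ is $n$-Lipschitz.
\item $-5<w(G)\le0$.
\item If $j\ge\max(k,w(Y))$, then $Y$ cuts every leaf segment of length $\lambda^{j+6}$ in $G_k$.
\item If the projection of $Y$ to $\Ax(\phi)$ lies near the ray through the $G_m$ with $m\le0$, then $w(Y)$ is bounded above.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Take $m=0$. Let $B_j$ be the smallest free factor containing $R_j=\{u\in F:\sigma_j\subset u\sigma_0\}$. Then $g\in B_1$, and $B_{j+1}$ contains both $B_j$ and $\Phi(B_j)$. For some $j\le n$ we have $B_j=B_{j+1}$. This $B_j$ is $\Phi$-invariant and so carries $\Lambda^+$. Hence $B_n=F$.

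If an edge $\eps$ cuts $\sigma_0$, then every $u\eps$ with $u\in R_n$ cuts $\sigma_n$, which gives the first claim. If $Y'$ is compatible with $Y$ and does not cut $\sigma_n$, then the cutting segment in a common refinement collapses to a vertex of $Y'$. That vertex is fixed by $R_n$, which is impossible.

(2) Certainly $G$ cuts $\sigma_0$. If $G_5$ did too, then more than $20n$ of its edges would cut the image in $G$ of a single edge $E'$ of $G_5$. Such edges lie on every legal line through $E'$. But generic leaves are not eventually periodic, so along such a leaf there is a choice of legal continuation within $6n$ edges on each side of $E'$.

(3) The segment contains the image of an edge of $G_{j+4}$. In $G_j$ that edge maps over a translate of the path defining $\sigma_j$, with margins greater than $\vol(G_j)$. Apply Lemma~\ref{bcc}(1).

(4) Let $S_0\to\dots\to S_K$ be the part of the fold line from $G_C$ to $G_0$, for a large constant $C$. We use two results of Handel and Mosher.

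By the quasi-closest point property of projection diagrams \cite[Section 5.1]{RI}, there are an index $J$, with $S_J$ boundedly close to $G_0$, and a foldable sequence $T_0\to\dots\to T_J\to Y$ with the following property. For $i\le J$ the splittings $S_i$ and $T_i$ have a common collapse, the collapses commute with the maps in the two sequences, and the collapsed subgraphs are the preimages of those at time $J$.

By the Two Over All Theorem \cite{RII}, a foldable map between splittings at distance at least $k\Delta(n)$ sends some natural edge across $2^{k-1}$ translates of every natural edge.

Apply this to $T_0\to T_i$ and $T_i\to T_J$ for an intermediate $i$. We get a natural edge of $T_0$ whose image in $T_J$ has eight nonoverlapping subpaths, each crossing every edge orbit. Let $\gamma$ run from an uncollapsed edgelet in the first to one in the last. In the metric pulled back from $Y$, the path $\gamma$ is longer than $2\vol(T_J)$, so $Y$ cuts it. The two end edgelets also belong to $S_J$. They come from a single natural edge of the common collapse at time $0$, and hence from a single natural edge of $S_0$. So $Y$ cuts the image in $S_J$ of an edge of $G_C$, and therefore cuts $\sigma_{C+1}$.
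\end{proof}

Let $\K(D,L)$ be the set of outer automorphisms that move each $G_m$ with $|m|\le L$ a distance at most $D$.

\subsection{Elliptic elements that almost fix a long segment}\label{SEll}

\begin{prop}\label{elliptic}
For each $D$ there is $L=L(n,D)$ such that every elliptic $\theta\in\IA(3)\cap\K(D,L)$ fixes all the classes $[g_m]$. In particular $\theta$ preserves $\Lambda^+$.
\end{prop}

\begin{proof}
\emph{Step 1: $\theta$ fixes a splitting.}
Suppose that $\B$ is $\theta$-invariant and that $x,y\in\FS(F;\B)$ are boundedly close in $\FS(F)$ to $G_{-L}$ and $G_L$. This holds for $\B=\emptyset$. Let $[A]$ be the support of an attracting lamination of $\theta$. We show that $A$ can be added to $\B$.

For any $k$, a geodesic $[x,\theta^kx]$ in $\FS(F;\B)$ contains a point $x_1$ whose displacement under $\theta^k$ in that graph exceeds the translation length by at most a constant $C_0(n)$. Fix $k$ with $kc>C_0$. By Fact~\ref{complex}(1), $x_1$ is boundedly close to $x$ in $\FS(F)$. Define $y_1$ in the same way.

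If $\theta$ were loxodromic on $\FS(F;\B)$, then $x_1$ and $y_1$ would be boundedly close to its axis there. In $\FS(F)$ that axis is a $\theta$-periodic uniform reparameterized quasigeodesic. It would have large diameter and hence be unbounded, although $\theta$ is elliptic on $\FS(F)$.

So $x_1$ is joined to $\theta^kx_1$ by a path of length at most $C_0$ in $\FS(F;\B)$. If $A$ were elliptic at no vertex of this path, its minimal subtrees would form a path of length at most $C_0$ in $\FS(A)$. But $\theta^k$ translates $\FS(A)$ by at least $kc$. Hence both $A$ and $\B$ are elliptic in a splitting near $x$, and likewise near $y$. Replace $\B$ by the support of $\B$ and $A$.

After boundedly many steps, $\B$ is proper and carries all attracting laminations of $\theta$. Fact~\ref{level}(4) gives a fixed splitting $T_0$.

\smallskip
\emph{Step 2: two fixed splittings with distant wells.}
Assume for now that $T_0$ projects to the half of the axis where $m\le0$. Then $w(T_0)\le C$ for a bounded $C$, by Lemma~\ref{well}(4). Choose a fixed splitting $T_1$ that minimizes $i(T_1,G_L)$. For $k\le4^n$, the well of $\theta^kG_L$ is within a bounded amount of $L$. If $w(T_1)$ were much smaller, Lemma~\ref{few} would apply to the segment of $T_1$ cutting $\sigma_{w(T_1)+n}$. Surgery along a fixed wave would then decrease $i(T_1,G_L)$. So, after increasing $C$, we have $w(T_1)\ge L-C$.

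\smallskip
\emph{Step 3: fixed conjugacy classes.}
Let $S$ be a refinement of $T_1$ on which $F$ acts freely, and let $C\le m\le L-C-n-2$. Let $\eps$ be an edge of $T_0$ cutting $\sigma_m$, and let $\Theta$ be the lift fixing $\eps$. Each $\theta^kS$ is compatible with $T_1$, so it has a vertex that sees $\sigma_{m+1}$. That vertex lies in the slices of both $\eps$ and $g_m\eps$. Hence the slice of $\eps$ in $S$ meets its translate by $\Theta^{-k}(g_m)$. This confines $\Theta^{-k}(g_m)$ to a finite set independent of $k$, so $\theta$ fixes $[g_m]$.

By the chain condition there is a bounded $j$ such that the McCool group of $[g_0],\dots,[g_j]$ also fixes $[g_{j+1}]$. Conjugating by powers of $\phi$, we see that an element fixing $j+1$ consecutive classes fixes all later ones. The same argument applies to earlier ones. So for large $L$, the element $\theta$ fixes every $[g_m]$.

Finally, suppose $T_0$ projects to the other half of the axis. The argument for $\phi^{-1}$ shows that $\theta$ preserves $\Lambda^-$. Then $\theta$ fixes both endpoints of the axis and, being elliptic, moves the whole axis a bounded distance. Shifting indices returns us to the case already treated.
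\end{proof}

The last remark also shows that the proposition applies to every elliptic element of $\IA(3)$ that preserves $\Lambda^+$.

\subsection{Finding an elliptic element}\label{SFlux}

Translation along a segment is additive only up to a bounded error, so applying the pigeonhole principle to translation lengths is not enough. We apply it to the lengths of all tiles at once.

\begin{prop}\label{flux}
For each $D$ there are $J$ and $L$, depending only on $n$ and $D$, with the following property. If $\tau(\phi)\le D$ and $h_0,\dots,h_J\in\K(D,L)$, then $h_i^{-1}h_j$ is elliptic for some $i\ne j$.
\end{prop}

\begin{proof}
Let $m$ be large, let $L\ge 4m$, and put $a=g_{2m}$. We first derive estimates for $h\in\K(D',3m)$. Here $C$ denotes constants depending only on $n$ and $D'$, and $m$ is much larger than $C$.

\smallskip
\emph{The length of $a$.}
We have $|w(hG_k)-k|\le C$ for $|k|\le 3m$. For $-m\le k\le2m-C$ we claim
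\begin{equation}\label{len}
\lambda^{2m-C}\le\ell_{hG_k}(a)\le\lambda^{2m+C}.
\end{equation}
The lower bound follows from Lemma~\ref{well}(3). For the upper bound, take an edge $\eps$ of $hG_k$ cutting $\sigma_{2m}$. Both $\eps$ and $a\eps$ cut $\sigma_{2m+1}$, and $hG_{2m+C}$ does not, so Lemma~\ref{bcc}(2) applies.

Taking $k=2m-C$ shows that $a$ crosses at most $\lambda^C$ edges of $hG_k$ per period. So its axis in $hG$ is a concatenation of at most $\lambda^C$ leaf segments of $hG$ per period.

\smallskip
\emph{Lengths are almost linear in tiles.}
Let $Y=hG$ and $b=h'(a)$, where $h,h'\in\K(D',3m)$. The axes of $b$ in $G$ and in $Y$ both have the form just described. The half-spaces along these axes that contain the repelling endpoint of $b$ form two chains under inclusion. By Lemma~\ref{well}(3), applied to $h$ and $h^{-1}$, each interval of length $\lambda^C$ in one chain has a member of the other chain between its ends. This has two consequences.
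\begin{itemize}
\item An interval of length $x$ in one chain has between its ends an interval of the other chain of length at most $\lambda^C(x+1)$. To see this, chop the latter into pieces of length $\lambda^C$.
\item Every member of one chain lies between the ends of an interval of length at most $\lambda^C$ in the other. To see this, choose members of the other chain just before and just after it, and use the first item.
\end{itemize}
For a path $t$ in $G$, let $|t|_Y$ be the length of the segment of $Y$ cutting it. If $t$ is the image of an edge of $G_m$, then $\lambda^{m-C}\le|t|_Y\le\lambda^{m+C}$, since a translate of $t$ occurs in the axis of $a$.

Apart from total length $\lambda^{m+C}$, one period of $b$ in $G$ is covered by nonoverlapping tiles $t$ of this kind. Each edge of the axis in $Y$ cuts either one of these tiles or a path of length $\lambda^C$ that meets the complement of their interiors. Hence
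\begin{equation}\label{lin}
\sum_t|t|_Y\ \le\ \ell_Y(b)\ \le\ (1+\lambda^{C-m})\sum_t|t|_Y .
\end{equation}
The tiling does not depend on $Y$.

\smallskip
\emph{The pigeonhole argument.}
Fix an integer $K$, to be specified below, and put $Y_j=h_jG$. There are fewer than $3n$ orbits of tiles $t$. The numbers $\log_\lambda|t|_{Y_j}-m$ lie in an interval depending only on $n$ and $D$. So if $J$ is large in terms of $K$, there are $i\ne j$ for which these numbers agree to within $1/(2K)$ for every $t$. Put $\theta=h_i^{-1}h_j$.

Choose $m$ large in terms of $K$, and apply \eqref{lin} to $b=h_i\theta^{-k}(a)$ for $0\le k<K$. It shows that $\ell_{\theta^kG}(a)$ and $\ell_{\theta^{k+1}G}(a)$ differ by a factor of at most $\lambda^{1/K}$. So
$$\lambda^{-1}\le\ell_{\theta^KG}(a)/\ell_G(a)\le\lambda .$$

Suppose that $\theta$ is loxodromic. Since $\tau(\theta)\ge c$, the points $G_k$ with $|k|\le L$ are boundedly close to its axis. So $\theta^K$ shifts them by an integer $s$ with $|s|\ge Kc/D-1$. More precisely, $\theta^K\phi^{-s}\in\K(D',3m)$ with $D'$ independent of $K$, and $|s|\le m$ if $m$ is large. By \eqref{len} the ratio above is $\lambda^{-s}$, up to a factor $\lambda^{C}$ with $C$ independent of $K$. This is a contradiction for large $K$.
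\end{proof}

\subsection{Proof of Theorem~\ref{overlap}, and a corollary}

We may assume that $\phi\in\IA(3)$ is as in Section~\ref{SWells}. Choose $\phi'=h\phi^{\pm1}h^{-1}$ to translate in the same direction as $\phi$ along the overlap. The elements $h_j=\phi'^{-j}\phi^j$, for $0\le j\le J$, move each point of a segment of length $(L-2J-2)\tau(\phi)$ a distance bounded independently of $J$ and $L$.

Some $h_i^{-1}h_j$ with $i\ne j$ is elliptic. Indeed, if $h_1$ is not elliptic, then it is loxodromic with bounded translation length and its axis passes near this segment. Proposition~\ref{flux} then applies with a bounded power of $h_1$ in the role of $\phi$.

By Proposition~\ref{elliptic}, the element $h_i^{-1}h_j=\phi^{-i}\phi'^{\,i-j}\phi^j$ preserves $\Lambda^+$. So $\phi'^{\,i-j}$ fixes the endpoints of $\Ax(\phi)$. By Fact~\ref{complex}(3), $h$ preserves $\{\Lambda^+,\Lambda^-\}$. \qed

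\begin{cor}\label{moved}
For $n\ge 3$ there are a finite index subgroup $O<\IA(3)$ and an integer $N$ with the following property. If $\phi,\psi\in O$ and $\psi$ moves an attracting lamination $\Lambda$ of $\phi$, then $\phi^N,\psi^N$ is a free pair.
\end{cor}

\begin{proof}
Let $O$ preserve the colors of Fact~\ref{proj}(2), and let $[A]$ be the support of $\Lambda$. We first check that if a nonzero power $\gamma^k$ of $\gamma\in O$ preserves $\Lambda$, then so does $\gamma$. By Fact~\ref{level}(1), $\gamma$ preserves $[A]$. If $\gamma^k$ is loxodromic on $\FS(A)$, then $\gamma$ has the same fixed points. If it is elliptic, then it fixes the classes $[g_m]$ defined in $A$, and hence so does $\gamma$. In particular, no element of $O$ exchanges $\Lambda$ with its dual lamination.

Let $X$ be $\FS(F)$ if $A=F$. Otherwise let $X$ be the hyperbolic space containing $\FS(A)$ given by Fact~\ref{proj}. Then $\tau(\phi)\ge c$ on $X$. Condition (W) holds for elements that move $[A]$ by Fact~\ref{proj}(1), and for the others by Theorem~\ref{overlap} applied in $A$. Now apply Lemma~\ref{pingpong}.
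\end{proof}

\section{Theorem~\ref{poly}: Relatively polynomially growing pairs}\label{SPoly}

\paragraph{Standing assumptions.}
Throughout this section $\phi$, $\psi$ and $\F$ are as in Theorem~\ref{poly}, and all splittings are relative to $\F$. Each of $\phi,\psi$ fixes a splitting by Fact~\ref{level}(4), so neither is trivial.

We place a $\phi$-fixed splitting $T$ and a $\psi$-fixed splitting $T'$ in minimal position. We then show that a uniform power of $\phi$ turns any half-space that looks locally like $T'$ into one that looks locally like $T$.

\subsection{Minimal position}

Let $\phi$ fix $T$. For a direction $d$, let $t_d$ be the lift of $\phi$ that fixes $d$. Two directions $d,d'$ at a vertex are \emph{parallel} if $t_d=t_{d'}$. Let $v$ be a vertex with stabilizer $A$.
\begin{itemize}
\item $v$ is \emph{inert} if all directions at $v$ are parallel. Their common lift then centralizes $A$ and preserves every set sitting at $v$.
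\item $v$ is \emph{rigid} if $A\ne1$ and there is no $\phi$-fixed splitting of $A$ in which all the $t_d$, for $d$ at $v$, are elliptic.
\end{itemize}
We call $T$ \emph{adapted} if its vertices are equivariantly labeled rigid or inert, in accordance with these definitions, and each edge joins vertices with different labels. Vertices of valence two are allowed.

Adapted splittings exist. In a fixed splitting with the largest number of natural edge orbits, the vertices with nontrivial stabilizer are rigid and the others are inert. Some vertex is rigid, because $\phi\ne1$. Collapse the edges between inert vertices and subdivide those between rigid vertices.

Choose $T$ adapted to $\phi$ and $T'$ adapted to $\psi$ so as to minimize $i(T,T')$ and then the total number of edge orbits. No half-space of $T$ is a half-space of $T'$.

\begin{lemma}\label{minimal}
The following hold, and they also hold with $T$ and $T'$ exchanged.
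\begin{enumerate}
\item Parallel directions in distinct orbits at a rigid vertex of $T$ have disjoint slices in $T'$.
\item No wave of $T'$ in $T$ is fixed. In particular all such waves are at rigid vertices.
\end{enumerate}
\end{lemma}

\begin{proof}
Folding parallel directions $d,d'$ in distinct orbits at a rigid vertex gives an adapted splitting. It merges inert vertices, and replaces the two edges by one edge with half-space $H(d)\cup H(d')$. If the two slices meet, then every edge crossing this union crosses $H(d)$ or $H(d')$. This contradicts minimality, and proves (1).

Let $P=K\cap H$ be a fixed wave with base $e$, where $K$ is a half-space of $T'$. If $K$ does not cross $H$, then $K=P$ or $K^c=H-P$, and we obtain a common fixed splitting. So $K$ crosses $H$, and Lemma~\ref{wave}(2) applies.

At an inert vertex, surgery unfolds $e$ into two edges at the adjacent rigid vertex and divides the inert vertex. The result is adapted and has smaller intersection number.

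At a rigid vertex, $P$ cannot divide $\bdy A$, since its translates would define a fixed splitting of $A$ with every $t_d$ elliptic. So one of $P$ and $H-P$, say $P$, is a finite union of directions. These are parallel to $e$ by Fact~\ref{level}(5). They and $e$ lie in distinct orbits, because the translates of the finite union $P\cup H(e)$ are nested. Folding them all with $e$ replaces them by one edge with half-space $H-P$, and again the intersection number decreases.
\end{proof}

\subsection{Axes at a rigid vertex}

Fix a rigid vertex $v$ of $T$ with noncyclic stabilizer $A$. Let $M$ be the group generated by $A$ and the lifts $t_d$ for $d$ at $v$, so that $M/A\cong\Z$. It acts on each $\phi$-fixed splitting of $A$.

\begin{lemma}\label{windows}
There is $\omega=\omega(n)$ with the following property. For every splitting $Y$ of $A$ there are a fixed splitting $Q$ of $A$ and a direction $d$ at $v$ such that $t_d$ is loxodromic on $Q$ and $Y$ cuts every segment of its axis consisting of $\omega$ periods.
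\end{lemma}

\begin{proof}
Call $d$ \emph{active} if $t_d$ is loxodromic on some fixed splitting of $A$. The $M$-stabilizer of an edge of one fixed splitting is elliptic in any other, since it preserves a finite slice or an edge. So any two fixed splittings are dominated by a third \cite[Proposition 2.2]{GL3}. Hence there is a fixed $Q$ on which every active $t_d$ is loxodromic. Surgery along a fixed wave preserves this property, because the new tree folds $M$-equivariantly onto the old one. Choose such a $Q$ minimizing $i(Q,Y)$.

Put $\omega=4^n+n+2$ and suppose the conclusion fails. For one $d$ in each active orbit, take an uncut segment of $\omega$ periods, and let $\gamma_d$ be its last $n+2$ periods. Then no $\phi^kY$ with $0\le k\le4^n$ cuts $\gamma_d$. If the return groups of the $\gamma_d$ fill $A$ together with $\F$, then Lemma~\ref{few} and surgery contradict the choice of $Q$. So suppose they do not.

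Let $\eps$ be the first edge of $\gamma_d$, and write $t_d^j\eps=u_j\eps$ with $u_j\in A$. Then $t_du_jt_d^{-1}=u_{j+1}u_1^{-1}$. As in Lemma~\ref{well}(1), the smallest free factor $B_d$ containing $u_1,\dots,u_{n+1}$ is normalized by $t_d$. The support in $A$ of $\F$ and the $B_d$ is proper and $\phi$-invariant. By Fact~\ref{level}(4) it is elliptic in a fixed splitting of $A$. There each active $t_d$ fixes the vertex fixed by $B_d$, and the other $t_d$ are elliptic by definition. This contradicts rigidity.
\end{proof}

Call a segment of $Q$ a \emph{window} if it is cut by $\phi^jY$ for every $j\in\Z$. The segments in Lemma~\ref{windows} are windows, and $M$ permutes the windows. In the next lemma we regard half-spaces as subsets of $\bdy A$, so that each $t_d^k$ is an isomorphism from $Y$ to $\phi^kY$.

\begin{lemma}\label{tie}
Let $Y$ be a one-edge splitting of $A$, and let $|k|\ge14$. Let $C$ and $C'$ be half-spaces of $Y$ and $\phi^kY$ that lie beyond opposite ends of a segment of $Q$ containing four nonoverlapping windows. If $x\in C$ is a vertex and $t_d^kx=t_{d'}^kx\in C'$, then $d$ and $d'$ are parallel.
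\end{lemma}

\begin{proof}
Write $t=t_d$ and $t'=t_{d'}$. Let $\Sigma\subset Q$ be obtained by deleting every half-space that is disjoint in $\bdy A$ from some half-space of $Y$ containing $x$. It is a subtree. It is nonempty, because it contains the axis or fixed point of any nontrivial element fixing $x$. It contains no window. We have $t^k\Sigma=t'^k\Sigma$, and the bridge $I$ from $\Sigma$ to this subtree contains the four given windows.

Call $t$ \emph{straight} if it is loxodromic and its axis meets $\Sigma$. If $t$ is not straight, then $I=\beta\cdot\alpha\cdot t^k(\beta)^{-1}$. Here $\beta$ is the nontrivial bridge from $\Sigma$ to the axis or fixed set of $t^k$, and $|\alpha|=|k|\tau(t)$. So if neither $t$ nor $t'$ is straight, then $t^k$ and $t'^k$ agree on the first edge of $I$. They are then equal, and $t=t'$ by uniqueness of roots.

Suppose $t$ is straight. Then $I\subset\Ax(t)$ and $|I|=|k|\tau(t)-|\Sigma\cap\Ax(t)|$. Since $\Sigma$ contains no $\langle t\rangle$-translate of a window, $|\Sigma\cap\Ax(t)|\le\tau(t)+|I|/4$. Hence $\tau(t)\le|I|/10$.

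If $t'$ is straight too, then $[t,t']\in A$ fixes an edge of $I$ and is trivial. So the axes agree, and the formula for $|I|$ gives $\tau(t)=\tau(t')$. Then $t^{-1}t'\in A$ fixes the axis, and $t=t'$.

Suppose finally that $t'$ is not straight, and write $I=\beta\cdot\alpha\cdot t'^k(\beta)^{-1}$. If $|\beta|\le\tau(t)$, then the two axes overlap in $\alpha$, which has length at least $4|I|/5$. They agree as before, so $t'$ is straight after all. If $|\beta|>\tau(t)$, then some $t^jt'^k$ reverses a subsegment of $\beta$. Its square fixes an oriented edge that it does not fix, contrary to Fact~\ref{level}(5).
\end{proof}

\subsection{Iterating a wave}

Let $\mathcal X$ be the set of splittings having a half-space $U$ that crosses a half-space $H'$ of $T'$ and satisfies $U\cap H'=K\cap H'$ for some half-space $K$ of $T$. Define $\mathcal X'$ by exchanging $T$ and $T'$. Note that $T'\notin\mathcal X$.

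\begin{prop}\label{finger}
There is a bounded $N$ such that $\phi^k(\mathcal X'\cup\{T'\})\subset\mathcal X$ for all even $k$ with $|k|\ge N$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{poly}, assuming Proposition~\ref{finger}]
Take $N$ even. By symmetry $\psi^k\mathcal X\subset\mathcal X'$. So each reduced word in $\phi^N,\psi^N$ that begins and ends with a power of $\phi$ takes $T'$ into $\mathcal X$, and is nontrivial. Every nontrivial reduced word is conjugate to one of this form.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{finger}]
By Lemma~\ref{wave}(1), the given splitting has a half-space $U$ with a wave $P=U\cap H=K\cap H$, where $K$ is a half-space of $T'$. Moreover either $U$ crosses $H$ or $U=K$. Let $e$ be the base, $v$ the vertex, and $A$ its stabilizer. By Lemma~\ref{minimal}, $v$ is rigid and $P$ is not fixed. Put $s=t_e^k$. We know nothing about $sU$ on $H(e)$, but $sU\cap H=sP$.

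It suffices to find a half-space $H'$ of $T'$ and a nonempty finite set $\Delta$ of directions at $v$ such that:
\begin{itemize}
\item[(a)] on $H'$, either $sU$ or its complement agrees with $\bigcup_{d\in\Delta}H(d)$;
\item[(b)] the sets $H(d)$, $d\in\Delta$, divide $H'$ and have pairwise disjoint slices;
\item[(c)] $sU$ divides the complement of $H'$.
\end{itemize}
Indeed, among these slices take one whose distance from the root of $H'$ is greatest. Let $H''\subset H'$ be the half-space rooted at its nearest vertex. Exactly one of the $H(d)$ meets $H''$, and it divides $H''$. So $sU$ and $H''$ satisfy the definition of $\mathcal X$.

Let $Y$ be the $A$-tree whose edges are the translates of the partition $\{P,H-P\}$. A direction $d\notin Ae$ is located at a vertex of $Y$. The direction $ge$ is located at the midpoint of the edge $g\{P,H-P\}$; we call it the \emph{base} of that edge. Each half-space of $Y$ corresponds to a half-space $gK$ or $gK^c$ of $T'$, and the two agree outside $H(ge)$.

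\medskip\noindent\textbf{Case 1: $P$ does not divide $\bdy A$.}
Taking complements if necessary, $P$ is a finite union of directions. As in Lemma~\ref{minimal}, these and $e$ lie in distinct orbits. One of them, $d$, is not parallel to $e$, so $sd=gd$ with $1\ne g\in A$. Take $H'=gK\subset gP\cup H(ge)\subset H$. Then $sU\cap H'=sP\cap gP$. This consists of the directions $gd'$ with $d'$ in $P$ and $sd'=gd'$. All such $d'$ are parallel to $d$, by uniqueness of roots. So (a) and (b) hold by Lemma~\ref{minimal}(1).

For (c), note that $\bdy A$ misses both $H'$ and $sU$. If $U$ meets $H(e)$, then so does $sU$. Otherwise $U=K=P$. Since $\phi$ does not fix the splitting defined by $K$, the directions of $P$ are not all parallel, and $sP\not\subset gP$.

\medskip\noindent\textbf{Case 2: $P$ divides $\bdy A$, and $A=\langle a\rangle$.}
Identify $Y$ with $\R$ so that $a$ translates by one, $e$ is at $0$, and $P$ is the negative side. Each $d\notin Ae$ has a position $x(d)\in\Z+\frac12$. Write $t_ed=a^{n_d}d$. Then $n_d$ depends only on the orbit of $d$, we have $n_e=0$, and two directions are parallel exactly when their integers agree. A direction $d\ne e$ lies in $sP$ exactly when $x(d)<kn_d$.

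By rigidity the $n_d$ are not all zero. Exchanging sides if necessary, $\mu=\max kn_d\ge|k|\ge3$. Let $H'$ correspond to $(\mu-1,\infty)$. Then $sU\cap H'$ consists of the directions at $\mu-\frac12$ with $kn_d=\mu$, which are parallel and lie in distinct orbits. The complement of $H'$ contains a point of $\bdy A\cap sU$, and also contains $H(ae)$, which misses $sU$. So (a)--(c) hold.

\medskip\noindent\textbf{Case 3: $P$ divides $\bdy A$, and $A$ is not cyclic.}
Now $Y$ is a one-edge splitting of $A$. Put $Y'=sY$. The location of a direction $d$ in $Y'$ is the image under $t_d^k$ of its location in $Y$.

A \emph{particle} is a triple $(d,x,y)$ with $y=t_d^kx$, where $x$ is the vertex at which $d$ is located or, if $d\in Ae$, either endpoint of the edge with base $d$. A \emph{quadrant} is a pair $(J,J')$ of half-spaces of $Y$ and $Y'$ that are disjoint in $\bdy A$. A particle \emph{lies in} the quadrant if $x\in J$ and $y\in J'$. Each quadrant contains finitely many particles, because a compact set missing $\bdy A$ meets only finitely many $H(d)$.

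We need a parity observation. The element $t_d^{-k}t_{d'}^k\in A$ vanishes in $H_1(A;\Z/2)$, since $k$ is even and $\phi$ acts trivially on that group. The parity of the displacement of a vertex is a homomorphism $A\to\Z/2$. Hence
\begin{equation}\label{parity}
t_d^kx\text{ and }t_{d'}^kx\text{ are never adjacent.}
\end{equation}

\emph{A starting quadrant.}
Apply Lemma~\ref{windows} to get $Q$ and $d_0$, and let $p_0=(d_0,x_0,y_0)$ be a particle. Orient the axis of $t_{d_0}$ by $t_{d_0}^k$ and divide it into consecutive windows of $\omega$ periods. These are cut by an increasing sequence of half-spaces $J_i$ of $Y$, numbered so that $x_0\in J_1-J_0$. Put $C=J_2$ and $C'=t_{d_0}^k(J_{-1}^c)$. When $|k|\ge10\omega$, this is a quadrant as in Lemma~\ref{tie}. It contains $p_0$, and $x_0,y_0$ are not the roots of $C,C'$.

We look for a quadrant $(J,J')$ inside $(C,C')$ such that:
\begin{itemize}
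\item[(i)] it contains a particle whose direction is not the base of $J$;
\item[(ii)] the base of $J'$ has no particle with $x\in J$;
\item[(iii)] the directions of its particles are parallel, and at most one of them is in $Ae$.
\end{itemize}
This is enough. Translate by an element of $A$ so that the base of $J'$ is $e$, and let $H'$ correspond to $J$. By (ii), $H'\subset H$. So (a) holds, with $\Delta$ the set of directions that have a particle in the quadrant and meet $H'$. This set is nonempty by (i). Condition (c) holds because $C\cup C'\ne\bdy A$.

For (b), directions in distinct orbits are covered by Lemma~\ref{minimal}(1). Parallel directions $d$ and $gd$ at different vertices of $Y$ are separated by an edge of $T'$. If they are at the same vertex, then $g$ commutes with $t_d$ and fixes vertices in both $J$ and $J'$. Then $g=1$, since otherwise its endpoints would lie in $J\cap J'$.

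\smallskip
\emph{Maximal particles.}
Order the particles in $(C,C')$ by declaring $(d,x,y)\le(d',x',y')$ when $x'$ equals or lies beyond $x$, and $y'$ equals or lies beyond $y$, as seen from the roots. Let $(d,x,y)$ be maximal, and let $(J,J')$ be rooted at $x,y$. All particles in this quadrant have the same $x$ and $y$, so their directions are parallel by Lemma~\ref{tie}.

Suppose that none of these directions is in $Ae$. Then (i) and (iii) hold. If (ii) failed, then one of the two particles of the base of $J'$ would have first vertex $x$ and second vertex adjacent to $y$, contrary to \eqref{parity}. So in this situation we are done.

We may therefore assume that every particle in $(C,C')$ lies below a particle with direction in $Ae$. Apply this to $p_0$. After a translation, the edges $\eps\subset Y$ and $\eps'\subset Y'$ with base $e$ lie inside $C$ and $C'$. Let $(O,O')$ be the quadrant formed by their outer sides, and let $(J,J')$ be the quadrant rooted at their inner endpoints. Both are determined by $e$ alone. Indeed, $(O,O')$ is the only quadrant bounded by $\eps$ and $\eps'$, and $J$ is the smallest half-space that properly contains $O$ and is disjoint from $O'$. The same description applies to $J'$.

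Call $g\in A-\{1\}$ \emph{exceptional} if $g\eps$ lies in or bounds $J$, and $g\eps'$ lies in or bounds $J'$. If there is no exceptional element, then (i) and (ii) hold, and every particle $(d,x,y)$ in $(J,J')$ lies below a particle of $e$ itself. So $x\in\eps$ and $y\in\eps'$. By \eqref{parity} we have $y=t_e^kx$, and Lemma~\ref{tie} gives (iii).

\smallskip
\emph{The exceptional case.}
Let $g$ be exceptional. The edges $g\eps,g\eps'$ bound only one quadrant, so $gO\subset J$ and $gO'\subset J'$. There are two possibilities on the first side.
\begin{itemize}
\item If $gO=J$, then $g$ has translation length one and its repelling point is in $J$.
\item If $gO\ne J$, then $gJ\subsetneq J$ and the attracting point of $g$ is in $J$.
\end{itemize}
The same holds for $J'$. Since $J$ and $J'$ are disjoint, each possibility occurs once. So $g$ has one endpoint in $J$ and one in $J'$, and it has translation length one in a tree $Y^\circ\in\{Y,Y'\}$.

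Write $A=B*\langle g\rangle$, where $B$ is a vertex stabilizer of $Y^\circ$, and let $\widehat Y$ be the tree of this free product. In the common refinement of $Y^\circ$ and $\widehat Y$, any segment containing three edges of $\widehat Y$ contains an edge of $Y^\circ$. Apply Lemma~\ref{windows} to $\widehat Y$. Along the resulting axis, all segments of $3\omega$ periods are cut by $Y^\circ$, so they are windows for $Y$.

Repeat the whole construction with this axis, taking $|k|\ge30\omega$. The new starting quadrant is cut by $\widehat Y$, in which $g$ is elliptic. So it contains no translate of $(J,J')$. Hence no particle above the new $p_0$ has its direction in $Ae$, and a maximal such particle completes the proof.
\end{proof}

\section{Theorem~\ref{aut}: Automorphisms that commute in $\Out(F_n)$}

\subsection{Setup and reductions}

We induct on $n$, the case $n=1$ being trivial. Assume that the outer classes $\phi,\psi$ lie in $\IA(3)$ and that $\Phi,\Psi$ do not commute. Then no nonzero powers of $\Phi$ and $\Psi$ commute. Put $\Gamma=\langle\Phi,\Psi\rangle$, so that $[\Gamma,\Gamma]<F$.

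\paragraph{A common fixed point.}
Suppose $F\Gamma$ acts on a tree and $\Gamma$ fixes a point whose stabilizer $B<F$ has rank less than $n$. Then $\Gamma$ normalizes $B$, and $[\Gamma,\Gamma]<B$. By Fact~\ref{level}(3), $B$ is nonabelian. A commutator $[\Phi^k,\Psi^k]\ne1$ therefore acts nontrivially on $B$. By induction, bounded powers of the restrictions to $B$ form a free pair, and we are done.

\paragraph{A common fixed splitting.}
Suppose $\phi$ and $\psi$ fix a splitting. If $\Phi$ and $\Psi$ are both elliptic on it, we may assume that their fixed sets are disjoint. By Fact~\ref{level}(5) these are also the fixed sets of their nonzero powers, so the pair is free.

Otherwise one of them, say $\Phi$, is loxodromic. If $\gamma\Ax(\Phi)$ overlaps $\Ax(\Phi)$ for three periods, then $[\Phi,\gamma\Phi\gamma^{-1}]$ fixes an edge and is trivial. So $\gamma$ preserves the axis, and by Fact~\ref{level}(5) it does not reverse it. Then $[\Phi,\gamma]$ fixes the axis, so $\gamma$ commutes with $\Phi$. Lemma~\ref{pingpong} applies.

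\paragraph{The attracting tree.}
Now assume there is no common fixed splitting, and let $\F$ be a maximal proper invariant free factor system. By \cite{HM3,GH}, the group $\langle\phi,\psi\rangle$ contains an element that is fully irreducible relative to $\F$. Such elements are loxodromic on the relative free factor graph, and all others are elliptic \cite{GH}. Commuting elliptic elements generate a group with bounded orbits, so we may assume that $\phi$ is fully irreducible relative to $\F$.

Take a train track representative of $\phi$ on a splitting $G$ whose vertex groups form $\F$. Pass to a bounded power, and define $\lambda$ and $G_m$ as in Section~\ref{SWells}. Let $T$ be the $\R$-tree $\lim_{m\to-\infty}G_m$. We use the following standard properties \cite{BFH0,GaL,Gup}.
\begin{itemize}
\item $T$ has trivial arc stabilizers, its point stabilizers have rank less than $n$, and there are boundedly many orbits of directions at branch points.
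\item The projective class of $T$ depends only on $\phi$ and $\F$. So $F\Gamma$ acts on $T$ by homotheties, and the lifts of $\phi$ have ratio $\lambda$.
\item The generic leaves of the attracting lamination relative to $\F$ embed in $T$. Their images, which we call \emph{leaves}, are permuted by $F\Gamma$, and every arc is covered by finitely many of them.
\end{itemize}
Pass to bounded even powers so that $\phi$ and $\psi$ preserve each orbit of directions at branch points.

Each lift of $\phi$ has a unique fixed point $p$ in the completion of $T$, its \emph{center}. Each direction at $p$ that it fixes contains a unique invariant ray $R$ from $p$, called an \emph{eigenray}. We parameterize $R$ by distance from $p$. If $p\in T$, then every compact arc of $R$ lies in a leaf, because its preimage under a high power does.

Let $p$ be the center of $\Phi$. We may assume that $\Psi$ moves $p$. Then no power $\Psi^j$, $j\ne0$, fixes $p$. This is clear unless $\Psi$ is an elliptic isometry. In that case let $q$ be its fixed point nearest to $p$, and let $d$ be the direction at $q$ toward $p$. Since $\Psi$ is a square and moves $d$, the point $q$ is a branch point. So $u\Psi$ fixes $d$ for some $u\in F$. If $\Psi^j$ fixed $p$, then $(u\Psi)^j$ and $\Psi^j$ would agree on an arc and be equal. Uniqueness of roots would give $u=1$, a contradiction.

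\subsection{Eigenrays and leaves}

\begin{lemma}\label{rays}
There is a bounded $C$ such that the following hold.
\begin{enumerate}
\item No $u\ne1$ in $F$ translates an arc of a leaf of length $b$ along itself by less than $\lambda^{-C}b$.
\item Suppose that eigenrays of two lifts of $\phi$ share an arc $R[a,b]=R'[a',b']$ with the same orientation, and that $b\ge\lambda^C\max(a,a')$.  Then the lifts are equal.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $u\in F$, and a conjugate $u'$ of $u$ by a lift of $\phi^{-1}$, both translate an arc by less than a quarter of its length. Then $[u,u']$ fixes an arc, so $u$ and $u'$ commute. Being conjugate in $\Aut(F)$, they satisfy $u'=u^{\pm1}$. Their translation lengths differ by the factor $\lambda$, so both are zero, and $u=1$.

In (1), the arc contains the image of an edge of some $G_m$ with $\lambda^m\ge\lambda^{-3}b$. That image contains its own image under a lift of $\phi^{-1}$, so the previous paragraph applies. In (2), let the lifts be $\Phi_1,\Phi_2$, and take $u=\Phi_2^{-1}\Phi_1$ and $u'=\Phi_1^{-1}u\Phi_1$. Both translate $R[\lambda^{-5}b,\lambda^{-4}b]$ by at most $|a-a'|$.
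\end{proof}

The next lemma says that a leaf cannot narrowly miss a center.

\begin{lemma}\label{gap}
There is a bounded $C$ with the following property. Let $R$ be an eigenray of a lift $\Phi_0$ of $\phi$ with center $q$. If a leaf $\ell$ contains $R[\lambda^{-C}b,b]$, then $\ell$ contains $q$. It also contains an initial segment of length $\lambda^{-C}b$ of an eigenray in another direction at $q$, belonging to a lift of a power of $\phi$.
\end{lemma}

\begin{proof}
Suppose not, and take a sequence of counterexamples of rank $n$ with $C\to\infty$. Fix a nonprincipal ultrafilter and suppress the index. Call a length \emph{negligible} if its logarithm to base $\lambda$ tends to $-\infty$, and \emph{substantial} otherwise.

Let $J$ be so large that each two-coloring of $\{0,\dots,J\}$ has a monochromatic arithmetic progression with $10n$ terms. Rescale so that each leaf $\ell_j=\Phi_0^{-j}\ell$, for $0\le j\le J$, contains $R[\eps,3]$ with $\eps$ negligible. Reindex the $G_m$ so that $\lambda^{-1}\le\vol(G)<1$.

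Realize the $\ell_j$ in $G$, and let $r_j\subset\ell_j$ be the path over $R[2\eps,1]$, directed toward $q$. By bounded cancellation these paths have a common initial point, and they coincide in $G_m$ when $m$ is very negative. So equivariantly identifying some of them always gives a splitting that lies between $G$ and $T$.

\smallskip
\emph{Step 1: some quotient $G'$ of $G_{-J}$ has substantial volume, and in it the $r_j$ form at most two distinct paths.}
It suffices to show that, if three of the paths are distinct in a quotient of substantial volume $V$, then two can be identified while keeping the volume substantial. Suppose not.

For any two of the three, the length of the part not shared is at most $V$, by bounded cancellation. It is at least $V$ minus a negligible amount, since identifying them lowers the volume by no more than that length. So the three paths separate within negligible distance of one another.

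Two of them cannot both continue for a substantial length through natural edges of negligible length. Otherwise, identifying those portions would cost negligible volume and would substantially shorten the unshared part. So at least two of them enter substantial edges within negligible distance. The oriented edges entered lie in distinct orbits, by Lemma~\ref{rays}(1).

Identify all three paths for a further substantial length $\delta$. We take $\delta$ less than a third of the length of every substantial edge, and so small that a path not entering such an edge at once stays in negligible edges. Up to negligible errors, the volume falls by at least $2\delta$. The middle portions of the substantial edges are unaffected, so two of the paths still have an unshared part of length $V-\delta$. This exceeds the new volume, contrary to bounded cancellation.

\smallskip
\emph{Step 2: excluding negligible loops.}
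By the choice of $J$, the paths $r_j$ agree in $G'$ for $j$ in a progression with $10n$ terms and some difference $e$. Put $\Phi_1=\Phi_0^e$, and call the corresponding leaves $\ell^0,\ell^1,\dots$, so that $\Phi_1\ell^{i+1}=\ell^i$. Put $\eps_0=2\eps\lambda^J$.

For $0\le i\le2n+1$, let $G^{(i)}$ be the quotient of $G_{-ie}$ that identifies $\ell^0,\dots,\ell^{6n+i}$ over $R[\lambda^{-ie}\eps_0,1]$. All these trees map to $G'$, so they have substantial volume. Both $G^{(i)}$ and $\Phi_1^{-1}G^{(i)}$, suitably scaled, map to $G^{(i+1)}$.

Suppose a loxodromic $u\in F$ has negligible translation length in $G^{(1)}$. Then $u,\Phi_1^{-1}(u),\dots,\Phi_1^{-2n}(u)$ all avoid a substantial edge of $G^{(2n+1)}$. The free factor supports of $\F$ together with the initial terms of this list are proper, so two consecutive supports agree. That gives a $\phi$-periodic proper free factor system strictly containing $\F$, which is impossible. So $G^{(1)}$, and hence $G^{(0)}$, has no loxodromic of negligible translation length.

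Let $z\in G^{(0)}$ be the common point of $\ell^0,\dots,\ell^{6n}$ over $R(\eps_0)$. Suppose $u\ne1$ moves $z$ a negligible distance. Then $u$ fixes a vertex $y$ at negligible distance from $z$. The images of $y$ and $\Phi_1^{-1}y$ in $G^{(1)}$ are at negligible distance and have nontrivial stabilizers, so they coincide. Hence $\Phi_1$ fixes the image of $y$ in $T$, which must be $q$. Thus $u$ fixes $q$.

\smallskip
\emph{Step 3: the other side of $q$.}
Continue the leaves $\ell^0,\dots,\ell^{6n}$ beyond $z$ in $G^{(0)}$. By Step 2 none of them runs for a substantial length through negligible edges. So either they all continue together along the edge containing $z$ for a substantial length, or each enters a substantial edge within negligible distance. There are fewer than $6n$ orbits of oriented edges.

In either case we find $i<j$ and $u\in F$ fixing $q$ such that $\ell^i$ and $u\ell^j$ share a substantial arc beyond $z$, starting at negligible distance from $z$. The contraction $\Theta=u\Phi_1^{i-j}$ has center $q$ and takes $\ell^i$ to $u\ell^j$. So the shared arc contains a point $x$, at substantial distance less than one from $q$, with $\Theta x\in[q,x]$. Thus $[q,x]$ lies in an eigenray of $\Theta^{-1}$.

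This ray does not start in the direction of $R$. If it did, $u$ would fix an arc, the ray would be $R$, and $\ell^i$ would pass through $x$ twice. So $\ell^i$ meets two directions at $q$ and contains $[q,x]$. Applying a bounded power of $\Phi_0$ contradicts the choice of the counterexamples.
\end{proof}

\subsection{Proof of Theorem~\ref{aut}}

In each of two cases we construct a uniformly hyperbolic $\Gamma$-space to which Lemma~\ref{pingpong} applies with $g=\Phi$. In both, any element fixing the endpoints of the axis will fix $p$.

\medskip\noindent\textbf{Case 1: $p\notin T$.}
There is a single direction at $p$, with eigenray $R$. Let $X$ be the graph with vertex set $T$ in which two points are adjacent if they lie on a common leaf. The distance from $x$ to $y$ is the least number of leaves covering $[x,y]$. So arcs of $T$ give geodesics, and $X$ is uniformly hyperbolic. By Lemma~\ref{gap} no leaf contains $C$ periods of $R$. Hence $\tau(\Phi)\ge1/C$, and $R$ is the axis.

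Suppose that $R$ and $\gamma R$ share an arc $I$ whose $X$-length $|I|$ is a large multiple of $\tau(\Phi)$. Then $I$ contains many periods of both rays. If the orientations agree, Lemma~\ref{rays}(2) gives $\gamma R=R$. If they are opposite, then $I\cap\Phi^{-1}I$ and $I\cap\gamma\Phi^{-1}\gamma^{-1}I$ are disjoint subarcs at opposite ends of $I$. Each has $X$-length at least $|I|-\tau(\Phi)-O(1)$, which is impossible. So (W) holds.

\medskip\noindent\textbf{Case 2: $p\in T$.}
Let $\Y$ consist of the orbit of $p$ and all the branch points. Each direction at each $q\in\Y$ is fixed by a unique lift of $\phi$, and so contains a unique eigenray. For $q'\ne q$ in $\Y$, let $s(q,q')$ be the length of the initial segment of $[q,q']$ that lies in an eigenray at $q$. Put $X_q=\R$ and $\pi_q(q')=\log_\lambda s(q,q')$. These data are equivariant, and $\Phi$ translates $X_p$ by one. By Fact~\ref{proj}(1), it suffices to verify the projection axioms with a constant $K$ much larger than the constants $C$ above.

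\smallskip
\emph{The first axiom.}
Suppose that $d_q(q',q'')$ and $d_{q'}(q,q'')$ both exceed $K$. Let $b$ be the median of the three points, at distances $d$ and $d'$ from $q$ and $q'$.

Assume first that $d,d'>0$. Then an eigenray $R$ at $q$ passes through $b$ and continues toward $q'$ or $q''$, to total length at least $\lambda^Kd$. The same holds for an eigenray $R'$ at $q'$. They cannot both continue toward each other's centers, because $\lambda^K>2$. In the remaining cases we may exchange $q$ and $q'$ so that $R'$ continues toward $q''$, and either $R$ continues toward $q'$ or $d\le d'$. Then $R'$ contains $R[d,\lambda^Kd]$ and branches away from $R$ at $b$. This contradicts Lemma~\ref{gap}.

Assume next that $b=q$. Then an eigenray $R'$ at $q'$ passes through $q$ and continues toward $q''$, to length $\lambda^Kd'$. Extend this arc to a leaf. Let $s_-$ and $s_+$ be the lengths for which the leaf follows the eigenrays at $q$ toward $q'$ and toward $q''$. Lemma~\ref{gap} gives $\lambda^{-C}\le s_-/s_+\le\lambda^C$, and Lemma~\ref{rays}(2) gives $s_+\le\lambda^Cd'$. So $s(q,q'')=s_+$ and $s(q,q')=\min(s_-,d')$. Hence $d_q(q',q'')\le C$, a contradiction.

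\smallskip
\emph{The second axiom.}
Suppose that infinitely many $q_i$ have $d_{q_i}(q',q'')>K$. Let $b_i$ be the projection of $q_i$ to $[q',q'']$, and let $\rho_i$ be the larger of $s(q_i,q')$ and $s(q_i,q'')$. An eigenray at $q_i$ joins $[q',q'']$ at $b_i$, within distance $\lambda^{-K}\rho_i$ of $q_i$, and follows it up to parameter $\rho_i$. Pass to a subsequence so that these arcs have the same orientation, $b_i\to x$, and $\rho_i\to\rho$.

If $\rho>0$, then Lemma~\ref{rays}(2) shows that the $q_i$ are eventually equal. So $\rho=0$. Either a neighborhood of $x$ in $[q',q'']$ lies in a leaf with $x$ in its interior, or $x\in\Y$ and the germs of $[q',q'']$ at $x$ are germs of eigenrays.

In the second case, if $b_i$ is within $\lambda^{-K/2}\rho_i$ of $x$, then Lemma~\ref{rays}(2) gives $q_i=x$. So in both cases, for large $i$, the geodesic $[q',q'']$ contains a leaf arc extending $\lambda^{-K/2}\rho_i$ on each side of $b_i$. Lemma~\ref{gap} then gives $q_i=b_i$ and $d_{q_i}(q',q'')\le K/2+C$. This contradiction proves the axiom and the theorem. \qed

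\section{Completion of the proof of Theorem~\ref{main}}

We induct on $n\ge3$. After passing to bounded powers, $\phi$ and $\psi$ lie in the subgroup $O$ of Corollary~\ref{moved}, act trivially on $H_1(F;\Z/6)$, and fix each of their own attracting laminations. By that corollary we may assume that $\Gamma=\langle\phi,\psi\rangle$ fixes every attracting lamination of $\phi$ and of $\psi$. The free factor support $\F$ of these laminations is then $\Gamma$-invariant.

\medskip\noindent\textbf{Case 1: $\Gamma$ fixes a splitting.}
We may take a one-edge splitting. Let $A$ and $B$ be the stabilizers of the endpoints of an edge. Restricting the lifts that fix this edge gives a homomorphism $\Gamma\to\Aut(A)\times\Aut(B)$, which is injective because $n\ge3$. Apply the inductive hypothesis to $\Out(A)$ and $\Out(B)$, and then apply Theorem~\ref{aut}. In each factor, bounded powers of $\phi$ and $\psi$ either commute or form a free pair. If they form a free pair in one factor, they do so in $\Gamma$. Otherwise they commute.

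\medskip\noindent\textbf{Case 2: $\Gamma$ fixes no splitting, and $\F$ is proper.}
This is Theorem~\ref{poly}.

\medskip
These two cases prove the theorem, in ranks at most $n$, for all pairs with no attracting laminations.

\medskip\noindent\textbf{Case 3: the laminations jointly fill.}
Let $\mathcal C$ be the set of conjugacy classes fixed by $[\Gamma,\Gamma]$. It is $\Gamma$-invariant. Let $\Lambda$ be one of the laminations, with support $[A]$. An element of $[\Gamma,\Gamma]$ lies in the kernel of the expansion factor homomorphism of $\Lambda$, so it is elliptic on $\FS(A)$ \cite{HM2}. By Proposition~\ref{elliptic} it fixes the classes $[g_m]$ defined in $A$. Thus $\Lambda$ is a weak limit of classes in $\mathcal C$, and so $\mathcal C$ fills.

We use the canonical cyclic JSJ decomposition of $F$ relative to $\mathcal C$ \cite{GL2,GL3}, which has the following properties.
\begin{itemize}
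\item It is $\Gamma$-invariant, and the classes in $\mathcal C$ are elliptic in it.
\item Its flexible vertex groups are fundamental groups of compact surfaces $S_i$, which meet $\mathcal C$ only in peripheral classes. By Euler characteristic there are fewer than $n$ of them, each of rank at most $n$.
\item The group of outer automorphisms that fix each class in $\mathcal C$ and restrict trivially to each $\Out(\pi_1S_i)$ is virtually abelian.
\end{itemize}
Pass to bounded powers that preserve each $[\pi_1S_i]$, keeping the same set $\mathcal C$.

Neither $\phi$ nor $\psi$ grows exponentially on $\pi_1S_i$. Otherwise one of our laminations would be carried by $\pi_1S_i$, and a generic leaf would cross an essential simple closed curve of $S_i$. That leaf could not be a weak limit of classes in $\mathcal C$, all of which are elliptic in the cyclic splitting over the curve.

So the theorem is already known for the restrictions of $\phi$ and $\psi$ to each $\pi_1S_i$. If bounded powers form a free pair on some $S_i$, we are done. Otherwise bounded powers generate a group $\Gamma_1$ whose commutator subgroup fixes $\mathcal C$ and restricts trivially to every $S_i$. That commutator subgroup is virtually abelian, so $\Gamma_1$ contains no free pair. By Fact~\ref{level}(3), $\Gamma_1$ is abelian.

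\medskip
In every case the exponent used is bounded in terms of $n$. The factorial of this bound is the required $N$. \qed

\end{document}
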